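\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\ED}{ED}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\poly}{poly}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{Approximate Trace Reconstruction at Every Noise Rate\\ (in Average-Case)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many traces are needed to approximately reconstruct a uniformly
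random string $x\in\{0,1\}^n$ when each bit survives with only a small
probability $\rho$. For the deletion channel the answer is
$\exp(\Theta(\log^2(1/\rho)))$, for every fixed relative edit error
$\eps\le 1/10$ and every $n\ge\rho^{-1/2}$. Earlier upper bounds were
exponential in a power of $1/\rho$. Our algorithm also tolerates insertions, and
its running time is near-linear in $n$. The same bounds locate the threshold for
\emph{exact} reconstruction: a random string can be recovered from $\poly(n)$
deletion traces if and only if $\rho\ge\exp(-O(\sqrt{\log n}))$.

The algorithm aligns the traces coarsely and estimates the subsequence counts of
an unknown mixture of substrings of $x$. Our main step shows that these counts
reveal which short words occur contiguously in $x$, through the largest
eigenvalue of an explicit matrix.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Trace Reconstruction.}
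A \emph{trace} of a string $x\in\{0,1\}^n$ is a copy of $x$ corrupted by random
deletions, and possibly insertions. Trace reconstruction asks to recover $x$ from
few independent traces. We use a channel with two parameters. Before each bit of
$x$ it inserts $g$ uniformly random bits with probability $(1-\iota)\iota^g$, and
then it keeps the bit with the \emph{retention probability} $\rho$. The case
$\iota=0$ is the \emph{deletion channel}. We work in the average-case model, where
$x$ is uniformly random, and measure the error by the edit distance $\ED$, the
least number of insertions and deletions that turn one string into another.

Chakraborty, Das and Krauthgamer~\cite{CDK21} studied the channel with
$\iota=p/2$ and $\rho=(1-p)/(1-p/2)$ for a small noise rate $p$. They proved that
three traces give error $O(p^2\log(1/p)n)$, and conjectured that $\poly(1/\eps)$
traces give error $O(\eps pn)$. For the deletion channel, Chase and
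Peres~\cite{CP21} showed that error $\eps n$ can be achieved with a number of
traces that depends only on $\eps$ and $\rho$.

How does this number depend on the noise? At least $\Omega(1/\rho)$ traces are
needed just to see most bits once. The known upper bounds are exponential in a
power of $1/\rho$. We show that the truth is quasipolynomial. Throughout,
logarithms are to base $2$.

\begin{theorem}\label{thm:main}
Let $\rho\in(0,1]$, $\iota\in[0,1/2]$ and $\eps\in(0,1/2]$, and put
$\lambda=\log(2/\eps)$ and $\Lambda=\log(\lambda/\rho)$. There is a randomized
algorithm that, given $n,\rho,\iota,\eps$ and
\[
   T=\exp\Big(O\big(\Lambda^2+\Lambda\sqrt{\lambda}\big)\Big)
\]
traces of a uniformly random $x\in\{0,1\}^n$, outputs a string $z$ with
$\Pr[\ED(x,z)\le\eps n]\ge 1-\eps$. It performs $\tilde O(n)\cdot\poly(T/\eps)$
arithmetic operations in expectation. All implied constants are absolute.
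\end{theorem}

The probability is over $x$, the channel and the algorithm. The parameters may
depend on $n$, and $\eps=1/(2n)$ gives exact reconstruction.

The theorem covers the channel of~\cite{CDK21} for every $p<1$. For small $p$ it
yields their conjectured error $O(\eps pn)$ from $(1/\eps)^{o(1)}$ traces. Indeed,
if $p\log(1/p)\le\eps$ then their three traces suffice. Otherwise
$p=\Omega(\eps^2)$, and we apply Theorem~\ref{thm:main} with accuracy $\eps p$. The
success probability is then $1-\eps p$, rather than their $1-1/n$.

\paragraph{The Limit of Reconstruction.}
For the deletion channel, the dependence on $\rho$ is optimal up to the constant
in the exponent.

\begin{theorem}\label{thm:lower}
Consider the deletion channel with $\rho=2^{-h}$, where $h$ is large enough. Let
$n\ge\rho^{-1/2}$ and $T\le 2^{h^2/4-2h\log h}$. For every distribution of
$x\in\{0,1\}^n$, the mutual information between $x$ and $T$ traces is $O(n/h)$. If
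$x$ is uniform, then any algorithm that uses $T$ traces outputs a string $z$ with
$\ED(x,z)\le n/10$ with probability $O(1/h)$.
\end{theorem}

The first assertion holds for every distribution, so the lower bound also applies
to every code of constant rate. Together the two theorems give the following.

\begin{corollary}\label{cor:threshold}
Consider the deletion channel, a uniformly random $x\in\{0,1\}^n$, and success
probability $2/3$.
\begin{enumerate}
\item Fix $\eps\in(0,1/10]$. As $\rho\to0$, uniformly in $n\ge\rho^{-1/2}$, the
number of traces needed to reconstruct $x$ within edit distance $\eps n$ is
$\exp(\Theta(\log^2(1/\rho)))$.
\item Let $\rho=\rho(n)$. Exact reconstruction from $n^{O(1)}$ traces is possible
if and only if $\log(1/\rho)=O(\sqrt{\log n})$, and then it takes polynomially many
operations. It is possible from $n^{o(1)}$ traces if and only if
$\log(1/\rho)=o(\sqrt{\log n})$.
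\end{enumerate}
\end{corollary}

\subsection{Related Work}

Holenstein, Mitzenmacher, Panigrahy and Wieder~\cite{HMPW08} reconstructed a random
string exactly from $\poly(n)$ traces when the deletion probability is a small
constant. Peres and Zhai~\cite{PZ17} obtained $\exp(O(\sqrt{\log n}))$ traces for
fixed $\rho>1/2$. Holden, Pemantle, Peres and Zhai~\cite{HPPZ20} obtained
$\exp(O(\log^{1/3}n))$ for every fixed channel, and Rubinstein~\cite{Rub23} improved
this to $\exp(\tilde O(\log^{1/5}n))$. The algorithm of Chen, De, Lee, Servedio and
Sinha~\cite{CDLSS21} has an explicit dependence on $\rho$, and uses
$n^{O(\rho^{-1}\log(2/\rho))}$ traces.

For approximate reconstruction of random strings, the bound of~\cite{CP21} is
$\exp(C_\rho\log^{1/3}(1/\eps))$. That algorithm synchronizes the traces at runs of
$\Omega(1/\rho)$ zeros, which are exponentially rare in $1/\rho$. Chen et al.\ gave
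nearly tight bounds for small deletion probability~\cite{CDLSS22}, and showed that
a single trace is of almost no use as $\rho\to0$~\cite{CDLSS23}. We know of no
earlier lower bound for this problem that is superpolynomial in $1/\rho$. For a
\emph{fixed} channel, the bounds of~\cite{HPPZ20,Rub23,CP21} depend on $n$ or $\eps$
better than Theorem~\ref{thm:main} does. Our improvement is in the dependence on
the noise.

For worst-case strings, Burudgunte, Valiant and Wang~\cite{BVW26} recently proved
that $\exp(\rho^{-7/3}\log^{O(1)}n)$ traces suffice. For fixed $\rho$, later
preprints give a quasipolynomial-time algorithm and a lower bound of
$n^{\Omega(\log\log n)}$~\cite{OAI26}. No worst-case bound for exact reconstruction
can be quasipolynomial in both $n$ and $1/\rho$. Dud\'ik and Schulman~\cite{DS03}
constructed distinct strings of length $\lfloor\rho^{-1/2}\rfloor$ in which all
subsequences of length at most $k=\exp(\Omega(\sqrt{\log(1/\rho)}))$ occur equally
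often, and distinguishing these strings takes $\Omega(\rho^{-k/2})$ traces.

\subsection{Technical Overview}

As in~\cite{CDK21}, one trace serves as a reference. We divide it into blocks,
locate each block in the other traces, and reconstruct block by block. To locate a
block we compare majorities of intervals, from coarse scales to fine ones. This
method is due to~\cite{HPPZ20,CP21}, and Section~\ref{sec:align} gives a version with
polynomial dependence on $1/\rho$. For fixed $\eps$, it leaves an uncertainty of
$\poly(1/\rho)$ positions.

We then hold traces of suffixes of $x$ with unknown starting points. A linear
statistic of these traces estimates the number of occurrences of each short
\emph{subsequence}, averaged over an unknown mixture of substrings of a window of
length $O(L)$, where $L=\poly(1/\rho)$ (Section~\ref{sec:model}). The statistic is a
noncommutative form of the generating functions in~\cite{DOS17,NP17,HPPZ20}. The use
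of subsequence counts at high deletion rates goes back to~\cite{MPV14,BCFSS19}.
Subsequences of length $k$ cost $L^{O(k)}$ traces, so we can afford $k=O(\log L)$.

The main step is to recover the window from these averages
(Section~\ref{sec:moments}). Call a linear combination of subsequence counts a
\emph{polynomial}. The averages let us sum any low-degree polynomial over all ways
of cutting the substrings in the mixture into three parts $(u,v,u')$. For a word
$w$, there is a polynomial $Q_w(v)$ that vanishes at $w$ and is at least $1$
elsewhere. If $w$ does not occur in the window, then the sum of
$G(u,v,u')^2(1-Q_w(v))$ is nonpositive for every polynomial $G$.

For a typical $w$ that does occur, we find a $G$ that vanishes unless $v=w$, and so
makes the sum positive. It is built from the following observation. The $2^m$
extensions of a string by $m$ bits have linearly independent counts of subsequences
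of length at most $m$. The window has only $O(L^2)$ substrings. Hence, for some
$m=O(\log L)$, a typical substring can be separated by a polynomial of degree $m$
from \emph{all} substrings that end at least $m$ positions earlier. A product of such
polynomials pins down both cuts.

Searching for $G$ is an eigenvalue computation, in the manner of the localizing
matrices of Lasserre~\cite{Las01}. The detected words are assembled by their
overlaps, as in~\cite{CDLSS21}.

The lower bound has the same origin. With fewer than $2^{(1/4-o(1))\log^2(1/\rho)}$
traces, a typical block of length $\rho^{-1/2}$ leaves very few bits in each trace.
The traces then reveal only counts of subsequences that are too short to describe
the block (Section~\ref{sec:lower}).

\subsection{Preliminaries}\label{sec:prelims}

\paragraph{Subsequence Polynomials.}
Write $x(s,t]=x_{s+1}\cdots x_t$. We call $s$ and $t$ the left and right endpoints
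of this substring. Let $\binom z\alpha$ be the number of occurrences of $\alpha$ as
a subsequence of $z$, which is $1$ if $\alpha$ is empty. A \emph{polynomial} of degree
at most $D$ is a function $F(z)=\sum_{|\alpha|\le D}F_\alpha\binom z\alpha$ with real
coefficients. Its \emph{weight} is $\sum_\alpha|F_\alpha|$. Polynomials in three strings
are defined in the same way from the monomials
$\binom u\alpha\binom v\beta\binom{u'}{\alpha'}$, whose degree is
$|\alpha|+|\beta|+|\alpha'|$. It is classical that polynomials are closed under
products~\cite{CFL58}. We need a bound on the weight.

\begin{fact}\label{fact:product}
A product of polynomials whose degrees sum to at most $D\ge1$ is a polynomial of
degree at most $D$. Its weight is at most $D^D$ times the product of their weights.
\end{fact}
\begin{proof}
The product $\prod_i\binom z{\alpha_i}$ counts tuples of occurrences. Group the tuples
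by the relative order, with ties, of their at most $D$ positions. There are at most
$D^D$ orders. Each order is either impossible, or its tuples correspond bijectively
to the occurrences of one fixed word of length at most $D$. For three strings, apply
this to each string separately.
\end{proof}

\begin{fact}[Krasikov and Roditty~\cite{KR97}]\label{fact:KR}
If $v\ne w$ are binary strings of length $q$, then $\binom v\beta\ne\binom w\beta$ for some
$\beta$ with $|\beta|\le\lfloor\frac{16}7\sqrt q\rfloor+5$.
\end{fact}

Let $\mathcal A_k$ be the real algebra generated by noncommuting variables $X_0,X_1$,
with all monomials of degree greater than $k$ set to zero. An element with nonzero
constant term is invertible. Write $X_\alpha=X_{\alpha_1}\cdots X_{\alpha_{|\alpha|}}$ and
\[
  \Sig(z)=(1+X_{z_1})\cdots(1+X_{z_{|z|}})=\sum_{|\alpha|\le k}\binom z\alpha X_\alpha .
\]

\paragraph{Parameters.}
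Sections~\ref{sec:model}--\ref{sec:algo} use the following notation. Put
$\sigma=\iota/(1-\iota)\le1$. Then $\nu=\rho+\sigma\in[\rho,2]$ is the expected number of
output bits per source bit. For absolute constants $C_0,C_1$, set
\begin{align*}
 N&=4\lceil C_0\lambda/\rho\rceil, & b&=N^{10}, & L&=\lceil200b/\nu\rceil,
   & \Delta&=\lfloor L/50\rfloor,\\
 \ell&=\lceil200(\lambda+\log L)\rceil, & k_0&=\lfloor\tfrac{16}7\sqrt{2\ell}\rfloor+5,
   & D&=10m+62k_0, & k&=2D+2k_0+2,\\
 \tau&=C_1k\log L, & \delta&=\tau/L, & \gamma&=1-\delta, & T&=\lceil e^{4\tau}\rceil,
\end{align*}
where $m$ is the least power of two that is at least $8\log(3L)$. Here $L$ is the scale
of a block, $\Delta$ bounds the alignment error, $2\ell$ is the length of the words that
we detect, and $k$ is the length of the subsequences that we count.

We choose $C_1$ so that each factor $L^{O(k)}$ below is at most $e^{0.01\tau}$. Note that
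$N^{10}\le L\le N^{12}$ and $k=O(\log N+\sqrt\lambda)$, so $\tau=O(\sqrt N\log N)$. We then
choose $C_0$ large. In particular $m\le\ell\le N$, $k\le\tau\le N/10$ and
$\delta\le\rho/100$. Since $\log N=O(\Lambda)$, the value of $T$ is as in
Theorem~\ref{thm:main}.

\section{Probabilistic Generative Model}\label{sec:model}

\paragraph{The Channel.}
The channel can be run as a sequence of independent steps. With probability $\iota$, a
step outputs a uniformly random bit. Otherwise it consumes the next source bit, and
outputs that bit with probability $\rho$. The channel stops after consuming the last bit.

Concatenating traces of two strings gives a trace of their concatenation. The
algorithm can therefore pad $x$ with random bits of its own, and pad every trace by
simulating the channel. We add $n_0$ bits on the left, where $n_0$ is fixed in
Section~\ref{sec:align}, and infinitely many on the right, generated on demand. Thus
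$(x_t)_{t>-n_0}$ are independent uniform bits, and the unknown string is $x(0,n]$.

For a padded trace $y=y_1y_2\cdots$, let $o(t)$ be the number of bits output up to and
including the step that consumes $x_t$. Let $\pos(j)$ be the $t$ with
$o(t-1)<j\le o(t)$. The increments of $o$ are independent, have mean $\nu$, and exceed
$j$ with probability at most $2^{-j}$. By Bernstein's inequality, for an absolute $c>0$,
\begin{equation}\label{eq:bernstein}
 \Pr\big[|o(t+q)-o(t)-\nu q|\ge a\big]\le2\exp\big(-c\min(a^2/q,a)\big).
\end{equation}
Independence of the steps also gives the following.

\begin{proposition}[Restarting]\label{prop:restart}
Fix $x$, and let $\kappa\ge1$ be a stopping time for $y$, meaning that the event $\kappa=j$
is determined by $y(0,j]$. Let $S\in\{\pos(\kappa)-1,\pos(\kappa)\}$ be the index of the last
source bit consumed when $y_\kappa$ is output. Conditioned on all steps up to that
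moment, $y(\kappa,\infty)$ is distributed as a trace of $x(S,\infty)$.
\end{proposition}

\paragraph{Estimating Subsequence Counts.}
A trace of a suffix gives a geometrically weighted sum of the subsequence counts of
the prefixes of that suffix.

\begin{lemma}\label{lem:estimator}
There is a map $\Psi:\{0,1\}^{8L}\to\mathcal A_k$, computable with $L^{O(k)}$ operations,
whose values have coefficients of absolute value at most $L^{3k}$, with the following
property. Fix $x$, let $y$ be a trace of $x(s,\infty)$, and let $s'\ge s+1.9L$. Then every
coefficient of
\[
   \EX\,\Psi(y(0,8L])-\sum_{t=s}^{s'}\gamma^{t-s}\Sig(x(s,t])
\]
has absolute value at most $e^{-1.75\tau}$.
\end{lemma}

\begin{proof}
For $a\in\{0,1\}$ define
\[
  M_a=\gamma(1+X_a),\qquad V=\nu(\rho+\sigma\bar M)^{-1},\qquad Z_a=1+(M_aV-1)/\rho,
\]
where a bar denotes the average over $a$. From $(\rho+\sigma\bar M)V=\nu$ we get
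\begin{equation}\label{eq:identities}
  1-\rho+\rho Z_a=M_aV,\qquad 1+\sigma-\sigma\bar Z=(\nu-\sigma\bar MV)/\rho=V .
\end{equation}
Set $\Psi(y)=\nu^{-1}V\sum_{j=0}^{8L}Z_{y_1}\cdots Z_{y_j}$.

Let $\eta=\delta\rho/16\ge L^{-2}$. We use the submultiplicative norm
$\|\sum c_\alpha X_\alpha\|=\sum|c_\alpha|\eta^{|\alpha|}$. Each coefficient of an element is at most
$L^{2k}$ times its norm. We can write $V=V_0(1+\theta\bar X)^{-1}$, with
$V_0=\nu/(\rho+\sigma\gamma)\in[1,1/\gamma]$ and $0\le\theta\le1$. Hence $\|V-V_0\|\le2\eta$,
$\|V\|\le2$ and $\|M_aV-\gamma V_0\|\le4\eta$. The constant term of $Z_a$ is
$1-\delta/(\rho+\sigma\gamma)\in[0,1-\delta/2]$. Therefore
\begin{equation}\label{eq:contract}
 \|Z_a\|\le1-\delta/2+4\eta/\rho=1-\delta/4,\qquad \|M_a\|=\gamma(1+\eta)\le e^{-15\delta/16}.
\end{equation}
In particular $\|\Psi(y)\|\le8/(\rho\delta)\le L^2$, which gives the bound on its coefficients.

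Let $\Phi_t=\EX\sum_{j\ge0}Z_{y_1}\cdots Z_{y_j}$ for a trace $y$ of $x(t,\infty)$. The series converges
absolutely by~\eqref{eq:contract}. Conditioning on the first step, with $a=x_{t+1}$, gives
\[
 \Phi_t=\iota(1+\bar Z\Phi_t)+(1-\iota)\rho(1+Z_a\Phi_{t+1})+(1-\iota)(1-\rho)\Phi_{t+1}.
\]
Divide by $1-\iota$ and use~\eqref{eq:identities} to obtain $V\Phi_t=\nu+M_aV\Phi_{t+1}$. The $\Phi_t$ are
bounded and $\|M_a\|<1$, so iterating gives
\[
  \nu^{-1}V\Phi_s=\sum_{t\ge s}\gamma^{t-s}\Sig(x(s,t]).
\]
By~\eqref{eq:contract}, the terms with $j>8L$ on the left have total norm at most $L^2e^{-2\tau}$.
The terms with $t>s'$ on the right have total norm at most $2Le^{-1.78\tau}$. Multiplying by
$L^{2k}$ proves the lemma.
\end{proof}

\section{Recovering Substrings from Subsequence Counts}\label{sec:moments}

Fix a source position $P\in[-2L,n+2L]$. Its \emph{window} is $(P-\Delta,P+2L]$, and we put
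$P'=P+\lfloor3L/2\rfloor$. The window contains at most $(3L)^2\le2^{m/4}$ intervals, counting
the empty ones. In this section we recover most of the window from the subsequence
counts of an unknown mixture of its substrings.

\paragraph{Separating Polynomials.}
Call a polynomial \emph{$h$-tame} if it has degree at most $h$ and weight at most $L^{2h}$.

\begin{lemma}\label{lem:separate}
Let $h\ge1$, let $g$ be a string of length at most $3L$, and let $\mathcal F$ be a finite set of
strings. For all but at most $\frac43|\mathcal F|$ words $w\in\{0,1\}^h$, there is an $h$-tame polynomial
$F$ that satisfies $F(gw)=1$ and vanishes on $\mathcal F$.
\end{lemma}

\begin{proof}
Let $\phi(z)\in\mathbb R^{2^h}$ list the coefficients of degree exactly $h$ of
$\Sig(g)^{-1}\Sig(z)\in\mathcal A_h$. Then $\phi(gw)$ is the standard basis vector $\mathbf e_w$. The element
$\Sig(g)^{-1}$ is a product of $|g|$ geometric series, so the absolute values of its
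coefficients sum to at most $\binom{|g|+h}h\le(3L+1)^h$. Thus each coordinate of $\phi$ is a
polynomial of degree at most $h$ and weight at most $(3L+1)^h$.

Let $\Pi$ be the orthogonal projection onto the span of $\phi(\mathcal F)$. We have
$\sum_w\|\Pi\mathbf e_w\|_2^2=\operatorname{rank}\Pi\le|\mathcal F|$. So all but at most $\frac43|\mathcal F|$ words
satisfy $\|\Pi\mathbf e_w\|_2^2\le3/4$. For such a word let
\[
  f=\frac{\mathbf e_w-\Pi\mathbf e_w}{\|\mathbf e_w-\Pi\mathbf e_w\|_2^2},\qquad F(z)=\langle f,\phi(z)\rangle .
\]
Then $F(gw)=1$ and $F$ vanishes on $\mathcal F$. Since $\|f\|_2\le2$, the weight of $F$ is at most
$2^{1+h/2}(3L+1)^h\le L^{2h}$.
\end{proof}

Along a random string, the exceptions in Lemma~\ref{lem:separate} are very unlikely to be
dense. Let $\mathcal H=\{32,64,128,\dots,m\}$.

\begin{lemma}\label{lem:blocked}
Let $J$ be a set of $\ell$ consecutive integers. For every $t\in J$ fix a target interval
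$(s_t,t]$ of length between $m$ and $3L$. For every $t\in J$ and $h\in\mathcal H$ fix a family
$\mathcal F_{t,h}$ of at most $2^{h/4}$ intervals whose right endpoints are at most $t-h$. Call $t$
\emph{$h$-blocked} if no $h$-tame polynomial equals $1$ on $x(s_t,t]$ and vanishes on the substrings
of $x$ given by $\mathcal F_{t,h}$. Call $t$ \emph{blocked} if it is $h$-blocked for some $h\in\mathcal H$. Then
\[
  \Pr[\text{at least $\ell/4$ elements of $J$ are blocked}]\le2^{-\ell/20}.
\]
The same holds with left and right exchanged.
\end{lemma}

\begin{proof}
Whether $t$ is $h$-blocked depends only on the bits up to position $t$. Conditioned on the
bits up to position $t-h$, this event has probability at most $\frac432^{h/4-h}\le2^{-h/2}$, by
Lemma~\ref{lem:separate}.

Suppose that at least $\ell/4$ elements are blocked. Let $t_1$ be the largest, and say it is
$h_1$-blocked. Let $t_2$ be the largest blocked element that is at most $t_1-h_1$, say
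$h_2$-blocked, and continue in this way. The disjoint intervals $(t_i-h_i,t_i]$ cover all
blocked elements, so $\sum_ih_i\ge\ell/4$. Exposing the bits from left to right shows that, for a
given such list, every $t_i$ is $h_i$-blocked with probability at most
$\prod_i2^{-h_i/2}\le2^{-\ell/16}\prod_i2^{-h_i/4}$. The sum over all lists is at most
\[
 2^{-\ell/16}\Big(1+\sum_{h\in\mathcal H}2^{-h/4}\Big)^{\ell}\le2^{-\ell/16}(1+2^{-7})^\ell\le2^{-\ell/20}.
\]
Reversing strings preserves degree and weight, which gives the last assertion.
\end{proof}

\paragraph{Generic Windows.}
A \emph{split} of a string $z$ is a triple $(u,v,u')$ such that $z=u\,a\,v\,a'\,u'$ for some bits $a,a'$.
Consider integers $s,t$ with
\begin{equation}\label{eq:range}
  |s-P|\le\Delta,\qquad P+\Delta+m+1\le t\le P'-2\ell-m-1,
\end{equation}
and put $t'=t+2\ell$ and $w=x(t,t']$. We say that $t$ is \emph{isolated for $s$} if there is a polynomial
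$G(u,v,u')$, of degree at most $D$ and weight at most $L^{3D}$, such that
\begin{itemize}
\item $|G(x(s,t-1],\,w,\,x(t'+1,P'])|\ge1$, and
\item $G(u,v,u')=0$ whenever $(u,v,u')$ is a split of a substring of the window and $v\ne w$.
\end{itemize}
We say that $x$ is \emph{generic at $P$} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] No word of length $\ell$ occurs twice in $x(P-2L,P+2L]$.
\item[(G2)] For every $s$ in~\eqref{eq:range}, every $\ell$ consecutive values of $t$ in~\eqref{eq:range}
include one that is isolated for $s$.
\end{enumerate}

\begin{lemma}\label{lem:generic}
The string $x$ is generic at $P$ with probability at least $1-(\eps/L)^6$.
\end{lemma}

\begin{proof}
Two substrings of length $\ell$ at distinct positions are equal with probability $2^{-\ell}$, even if
they overlap. So (G1) fails with probability at most $16L^22^{-\ell}$.

For (G2), fix $s$ and $\ell$ consecutive values of $t$. We apply Lemma~\ref{lem:blocked} four times,
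with the targets and families below. The second and fourth applications have left and
right exchanged.
\begin{center}
\begin{tabular}{llll}
target & variable & for $h=m$: intervals of the window with & for $h<m$\\ \hline
$(s,t-1]$ & $u$ & right endpoint $\le t-1-m$ & none\\
$(t'+1,P']$ & $u'$ & left endpoint $\ge t'+1+m$ & none\\
$(t,t']$ & $v$ & right endpoint $\le t'-m$ & $(t-j,t'-j]$, $h\le j<2h$\\
$(t,t']$ & $v$ & left endpoint $\ge t+m$ & $(t+j,t'+j]$, $h\le j<2h$
\end{tabular}
\end{center}
Each family has at most $2^{h/4}$ members. With probability at least $1-4\cdot2^{-\ell/20}$, some $t$ is
blocked in none of the four applications. We show that this $t$ is isolated for $s$. Let $G$ be
the product of the following polynomials.
\begin{enumerate}
\item[(i)] The four separating polynomials for $h=m$, each in the variable shown in the table.
\item[(ii)] The polynomials $|v|-2\ell-j$ for $0<|j|<2m$, where $|v|$ is the number of zeros plus
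the number of ones in $v$.
\item[(iii)] The separating polynomials for $h<m$ from the last two rows, in the variable $v$.
\item[(iv)] For each $0<|j|<32$ such that $w_j=x(t+j,t'+j]$ differs from $w$, a polynomial
$\binom v\beta-\binom{w_j}\beta$ with $|\beta|\le k_0$ that is nonzero at $w$. It exists by Fact~\ref{fact:KR}.
\end{enumerate}
Each factor is $h$-tame for some $h$, and these values of $h$ sum to at most
$4m+4m+2m+62k_0=D$. By Fact~\ref{fact:product}, $G$ has degree at most $D$ and weight at most
$D^DL^{2D}\le L^{3D}$. At the triple $(x(s,t-1],w,x(t'+1,P'])$ every factor is a nonzero integer, so
$|G|\ge1$ there.

Now suppose $G(u,v,u')\ne0$ for a split of a substring of the window, and let $v$ occupy the
interval $(i,i']$. Then $u$ has right endpoint $i-1$, and $u'$ has left endpoint $i'+1$. The factors
(i) force $|i-t|<m$ and $|i'-t'|<m$. The factors (ii) then force $|v|=2\ell$, so
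$(i,i']=(t+j,t'+j]$ with $|j|<m$. The factors (iii) force $|j|<32$, and the factors (iv) force
$v=w$. Hence $t$ is isolated for $s$.

There are at most $L$ choices of $s$ and at most $2L$ choices of the consecutive values. The total
failure probability is at most $24L^22^{-\ell/20}\le24L^2(\eps/L)^{10}\le(\eps/L)^6$.
\end{proof}

\paragraph{The Local Decoder.}
In the next lemma the weights $\mu$ are unknown, and they may depend on $x$ in any way.

\begin{lemma}\label{lem:decoder}
There is a procedure that receives numbers $(\hat\mu_\alpha)_{|\alpha|\le k}$, performs $\poly(T/\eps)$ operations,
and returns a string of length at most $3L$, with the following guarantee. Suppose that $x$ is
generic at $P$, and that there are nonnegative weights $\mu(s,t)$ on the intervals $(s,t]$ of the window
such that
\begin{itemize}
\item $\mu(s,P')\ge e^{-1.6\tau}$ for some $s$ with $|s-P|\le\Delta$, and
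\item $\big|\hat\mu_\alpha-\sum_{s,t}\mu(s,t)\binom{x(s,t]}\alpha\big|\le e^{-1.7\tau}$ for all $|\alpha|\le k$.
\end{itemize}
Then the output is $x(s_0,s_1]$ with $|s_0-P|\le L/40$ and $P+1.4L\le s_1\le P+2L$.
\end{lemma}

\begin{proof}
For a polynomial $H$ in three strings, define
\[
  \langle H\rangle=\sum_{s,t}\mu(s,t)\sum_{(u,v,u')\text{ a split of }x(s,t]}H(u,v,u').
\]
For every string $z$ we have
\[
  \sum_{(u,v,u')\text{ a split of }z}\binom u\alpha\binom v\beta\binom{u'}{\alpha'}
   =\sum_{a,a'\in\{0,1\}}\binom z{\alpha\,a\,\beta\,a'\,\alpha'},
\]
as one sees by grouping the occurrences on the right by the positions of $a$ and $a'$. So if $H$
has degree at most $k-2$, the input determines $\langle H\rangle$ up to an error of $4e^{-1.7\tau}$ times the
weight of $H$.

For $w\in\{0,1\}^{2\ell}$ let
\[
  Q_w(v)=\sum_{|\beta|\le k_0}\left(\binom v\beta-\binom w\beta\right)^2 .
\]
Then $Q_w(w)=0$, and $Q_w(v)\ge1$ for every $v\ne w$. This follows from Fact~\ref{fact:KR} if $|v|=|w|$,
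and from the terms with $|\beta|=1$ otherwise. Let $A_w$ be the symmetric matrix, in the monomial
basis, of the quadratic form
\[
   G\longmapsto\big\langle G(u,v,u')^2\,(1-Q_w(v))\big\rangle
\]
on polynomials $G$ of degree at most $D$. It has $2^{O(k)}$ rows. By Fact~\ref{fact:product}, each entry is
$\langle H\rangle$ for a known $H$ of degree at most $2D+2k_0=k-2$ and weight $L^{O(k)}$. We can therefore
compute a symmetric matrix $\hat A_w$ within operator norm $e^{-1.69\tau}$ of $A_w$. We \emph{accept} $w$ if
$\hat A_w$ has an eigenvalue greater than $e^{-1.65\tau}$. This amounts to testing whether one matrix is
positive semidefinite.

If $w$ does not occur in the window, then $1-Q_w(v)\le0$ in every term. So $A_w$ is negative
semidefinite and $w$ is rejected.

Next, take $s$ with $\mu(s,P')\ge e^{-1.6\tau}$. Let $t$ be isolated for $s$, with polynomial $G$, and let
$w=x(t,t+2\ell]$. All nonzero terms of $\langle G^2(1-Q_w)\rangle$ have $v=w$, and so are positive. One of them
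is at least $\mu(s,P')$. The coefficient vector of $G$ has Euclidean norm at most $L^{3D}$. Thus $A_w$
has an eigenvalue of at least $e^{-1.6\tau}L^{-6D}\ge e^{-1.61\tau}$, and $w$ is accepted.

Starting from the accepted words, repeatedly merge two strings that have a common substring of
length $\ell$, by superimposing them along it. Return the longest string that remains. If there is no
accepted word, or a merge is inconsistent, or a length exceeds $3L$, return the empty string.

By (G1), every merge joins two substrings of the window at their true positions. By (G2),
consecutive isolated values of $t$ differ by at most $\ell$, so their words overlap in at least $\ell$
positions. Hence one of the final strings covers $(P+\Delta+m+\ell,\,P'-m-\ell]$, which contains
$(P+L/40,\,P+1.4L]$. Every other final string overlaps it in fewer than $\ell$ positions, and so has
length at most $0.6L+\ell$. The longest string is therefore as claimed. The number of operations is
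$2^{O(\ell)}L^{O(k)}=\poly(T/\eps)$.
\end{proof}

\section{Coarse Alignment of the Traces}\label{sec:align}

Let $y^0$ be a reference trace, with functions $o^0$ and $\pos^0$, and let $y$ be another trace. Given an
index $R$ of $y^0$, we look for an index of $y$ that comes from nearly the same source position. Put
\[
  b_i=2^ib,\qquad K_i=(i+1)N^6,\qquad H_i=30K_ib_i .
\]
Let $I\ge0$ be minimal with $b_I\ge n+2L$, and let the left padding have length $n_0=\lceil3H_I/\rho\rceil$.

Let $\maj_i(y,j)\in\{-1,0,1\}$ be the sign of the number of ones minus the number of zeros in
$y(j,j+b_i]$. Bits with nonpositive indices are read as $0$. For a shift $d$ define
\[
 \score_i(R,d)=\sum_{h=1}^{K_i}\maj_i(y^0,R-20hb_i)\cdot\maj_i(y,R+d-20hb_i).
\]
The alignment procedure starts with $d=0$. For $i=I,I-1,\dots,0$, it replaces $d$ by the first
maximizer of $\score_i(R,\cdot)$ among the $33$ shifts $d+jb_i/4$ with $|j|\le16$. It returns
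$\kappa(R)=\max(R+d,1)$.

If stage $i$ starts with shift $d$, it reads $y$ only up to index $R+d-15b_i$, and the final shift is at
least $d-8b_i$. So the procedure never reads beyond the index that it returns. Hence, for fixed $y^0$
and $R$, the index $\kappa(R)$ is a stopping time for $y$.

\begin{lemma}\label{lem:align}
Fix $P\in[-2L,n+2L]$. With probability at least $1-e^{-N}$, both of the following hold.
\begin{enumerate}
\item For all $j$ with $|j-o^0(P)|\le1000b$, we have $|j-o^0(P)-\nu(\pos^0(j)-P)|\le b/20$.
\item For all $R$ with $\pos^0(R)=P$, we have $|\pos(\kappa(R))-P|\le\Delta-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d^*=o(P)-o^0(P)$. Consider the event $|d^*|\le4b_I$, and the following events for $0\le i\le I$.
\begin{enumerate}
\item[(A$_i$)] For all $t$ with $|t-P|\le2H_i/\nu$, we have $|o(t)-o(P)-\nu(t-P)|\le b_i/40$, and the same
holds for $o^0$.
\item[(B$_i$)] Among any $b_i/4$ consecutive source bits in this range, at least $\rho^2b_i/8$ are kept by
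both traces.
\end{enumerate}
By~\eqref{eq:bernstein} and the Chernoff bound, the events of scale $i$ fail with probability at most
\[
  O(H_i/\rho)\big(e^{-\Omega(\rho b_i/K_i)}+e^{-\Omega(\rho^2b_i)}\big)\le(2^iN)^{O(1)}e^{-\Omega((i+1)N^2)} .
\]
Since $P+n_0=O(H_I/\rho)$, the bound for $i=I$ also applies to the event $|d^*|\le4b_I$. All these events
depend only on the types of the channel steps. Condition on steps for which they hold. The source
bits and the inserted bits remain independent and uniform.

Since $o(\pos(j)-1)<j\le o(\pos(j))$ and $\nu\le2$, the event (A$_0$) gives, in both traces,
\begin{equation}\label{eq:regular}
  |j-o(P)-\nu(\pos(j)-P)|\le b/20\qquad\text{whenever }|j-o(P)|\le H_0 .
\end{equation}
This proves the first assertion. Likewise, $\pos^0(R)=P$ implies $|R-o^0(P)|\le b/20$.

Fix such an $R$, a scale $i$, and a shift $d$ with $|d-d^*|\le8b_i$. Give source position $t$ the
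coordinate $\nu(t-P)$, and put $a_h=R-o^0(P)-20hb_i$. By (A$_i$), the $h$-th block of $y^0$ in the score
contains the kept source bits with coordinates in $(a_h,a_h+b_i]$, up to an error of $b_i/40$ at each
end. The same holds for the $h$-th block of $y$, with $a_h+d-d^*$ in place of $a_h$. This has three
consequences.
\begin{itemize}
\item Different terms of the score involve disjoint sets of bits, and so are independent.
\item If $|d-d^*|>2b_i$, the two blocks of a term share no bits, and the term has mean $0$.
\item If $|d-d^*|\le b_i/8$, the two blocks cover a common range of coordinates of length at least
$3b_i/4$. By (B$_i$) and $\nu\le2$, they share at least $\rho^2b_i/8$ bits.
\end{itemize}
Let $f$ be the sign of a sum $Y$ of $b_i$ independent uniform signs. Two blocks that share a set $C$ of
bits give a term with mean $\sum_{C'\subseteq C}\hat f(C')^2$, where $\hat f$ denotes the Fourier coefficients.
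The coefficient of a singleton is $\EX|Y|/b_i$, and H\"older's inequality gives
$\EX|Y|\ge(\EX Y^2)^{3/2}/(\EX Y^4)^{1/2}\ge\sqrt{b_i/3}$. So in the third case each term has mean at least
$|C|/(3b_i)\ge\rho^2/24$.

By Hoeffding's inequality, a score differs from its mean by $\rho^2K_i/48$ or more with probability at
most $2e^{-\Omega(\rho^4K_i)}\le2e^{-\Omega((i+1)N^2)}$. There are $O(b_i^2)$ pairs $(R,d)$ at scale $i$. Summing over
$i$, all the failure probabilities in this proof total at most $e^{-N}$.

Suppose that no failure occurs, and that stage $i$ starts with $|d-d^*|\le4b_i$, as stage $I$ does. All its
candidates are within $8b_i$ of $d^*$, and one is within $b_i/8$. That candidate scores higher than every
candidate at distance more than $2b_i$. So the stage ends with $|d-d^*|\le2b_i$, which is what the next
stage requires. At the end, $|\kappa(R)-o(P)|\le2b+b/20$. By~\eqref{eq:regular},
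$|\pos(\kappa(R))-P|\le2.1b/\nu\le\Delta-1$.
\end{proof}

\section{Near-Linear-Time Approximate Trace Reconstruction}\label{sec:algo}

We now prove Theorem~\ref{thm:main}, using a reference trace $y^0$ and $T$ further traces $y^1,\dots,y^T$.

\paragraph{Description of the algorithm.}
Pad the traces as in Section~\ref{sec:model}. The algorithm then knows $o^0(0)$ and $o^0(n)$. Let
\[
  R_a=o^0(0)+100ab\qquad\text{for }-1\le a\le a^*=\Big\lceil\frac{o^0(n)-o^0(0)}{100b}\Big\rceil+1 .
\]
\begin{enumerate}
\item For each $a$ and each $j\in\{1,\dots,T\}$, align $y^j$ with index $R_a$ of $y^0$, obtaining an index
$\kappa_{a,j}$. Compute
\[
  \hat\mu^a=\frac1T\sum_{j=1}^T\Psi\big(y^j(\kappa_{a,j},\kappa_{a,j}+8L]\big).
\]
\item Apply the procedure of Lemma~\ref{lem:decoder} to the coefficients of $\hat\mu^a$. Call its output $z_a$.
\item For $a<a^*$, let the \emph{piece} $p_a$ be the part of $z_a$ that precedes the first occurrence of
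$z_{a+1}(0,\ell]$. The piece is empty if $|z_{a+1}|<\ell$ or there is no such occurrence.
\item Concatenate the pieces. If the known word $x(-\ell,0]$ occurs within the first $L$ bits, remove
everything up to the end of its first occurrence. Truncate to at most $n$ bits and output the result $z$.
\end{enumerate}

\paragraph{Correctness proof.}
Let $P_a=\pos^0(R_a)$. Condition on $x$, on the steps of $y^0$, and on the steps of each $y^j$ until it outputs
bit $\kappa_{a,j}$. By Proposition~\ref{prop:restart}, the remainders of the $y^j$ are independent traces of suffixes
$x(S_{a,j},\infty)$. Call block $a$ \emph{accurate} if every coefficient of $\hat\mu^a$ is within $e^{-1.75\tau}$ of its
conditional mean. By Lemma~\ref{lem:estimator} and Hoeffding's inequality, this fails with conditional
probability at most
\[
  2^{k+2}\exp\big(-Te^{-3.5\tau}/(2L^{6k})\big)\le e^{-N}.
\]

Call a position $P\in[-2L,n+2L]$ \emph{good} if $x$ is generic at $P$, the conclusions of Lemma~\ref{lem:align} hold
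at $P$ for every $y^j$, and every block $a$ with $P_a=P$ is accurate. Otherwise call $P$ \emph{bad}. The expected
number of blocks with $P_a=P$ is at most $\nu\le2$. Since $4\tau\le0.4N$ and $C_0$ is large,
\begin{equation}\label{eq:bad}
  \Pr[P\text{ is bad}]\le(\eps/L)^6+(T+2)e^{-N}\le(\eps/L)^5 .
\end{equation}

\begin{claim}\label{clm:block}
If $P_a$ is good, then $z_a=x(s_a,s_a']$ with $|s_a-P_a|\le L/40$ and $P_a+1.4L\le s_a'\le P_a+2L$. If moreover
$a<a^*$, then $0.49L\le P_{a+1}-P_a\le0.51L$. If both $P_a$ and $P_{a+1}$ are good, then $p_a=x(s_a,s_{a+1}]$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:align}, $|S_{a,j}-P_a|\le\Delta$ for all $j$. Let $\pi(s)$ be the fraction of $j$ with $S_{a,j}=s$. Put
$\mu(s,t)=\pi(s)\gamma^{t-s}$ on the intervals of the window of $P_a$. By Lemma~\ref{lem:estimator} and accuracy, the
coefficients of $\hat\mu^a$ are within $2e^{-1.75\tau}\le e^{-1.7\tau}$ of the subsequence counts weighted by $\mu$. Some
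$s$ has $\pi(s)\ge1/L$, and for this $s$,
\[
   \mu(s,P_a+\lfloor3L/2\rfloor)\ge\gamma^{1.52L}/L\ge e^{-1.6\tau}.
\]
Lemma~\ref{lem:decoder} now gives the first assertion. The second follows from the first part of
Lemma~\ref{lem:align}, because $R_{a+1}-R_a=100b$. If $P_{a+1}$ is also good, then $(s_{a+1},s_{a+1}+\ell]$ lies inside
$(s_a,s_a']$. By (G1), the word in this interval occurs nowhere else in $z_a$.
\end{proof}

Let $W=\sum_{P\text{ bad}}\big(1+o^0(P)-o^0(P-1)\big)$. It bounds both the number of bad positions and the
number of blocks $a$ for which $P_a$ is bad.

\begin{claim}\label{clm:error}
We have $\ED(x(0,n],z)=O(LW)$.
\end{claim}

\begin{proof}
Suppose first that $W=0$. The first part of Lemma~\ref{lem:align}, at the positions $0$ and $n$, gives
$P_{-1}\in[-0.51L,-0.49L]$ and $P_{a^*}\in[n+0.49L,n+1.01L]$. So every $P_a$ is good, and the pieces concatenate to
$x(s_{-1},s_{a^*}]$. By (G1) at position $0$, the last step outputs exactly $x(0,n]$.

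Now suppose that $W\ge1$. Call $p_a$ \emph{correct} if $P_a$ and $P_{a+1}$ are good. By Claim~\ref{clm:block}, the correct
pieces are disjoint substrings of $x(-3L,n+3L]$, and they appear in the right order. We have $P_a\in[1,n]$ for
$1\le a\le a^*-2$. Hence at most $2(W+4)$ pieces are incorrect, and each has length at most $3L$.

Let $t\in[L,n-L]$ have no bad position within distance $L$. By the first part of Lemma~\ref{lem:align} at $t$, there
are blocks $a<a'$ with $P_a\in[t-0.9L,t-0.3L]$ and $P_{a'}\in[t+0.3L,t+0.9L]$. The pieces $p_a,\dots,p_{a'-1}$ are correct,
and one of them covers $t$. So the correct pieces cover all but $O(LW)$ positions of $(0,n]$, and the concatenation
is within edit distance $O(LW)$ of $x(0,n]$. Removing the prefix adds at most $L$ to this distance. Truncation at
most doubles it, because the edit distance is at least the difference in length.
\end{proof}

The increments of $o^0$ have bounded second moment. By~\eqref{eq:bad} and the Cauchy--Schwarz inequality,
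$\EX W=O\big((n+L)(\eps/L)^{5/2}\big)$. Claim~\ref{clm:error} gives
\[
   \EX\,\ED(x(0,n],z)=O\big(n\,\eps^{5/2}L^{-1/2}\big)\le\eps^2n .
\]
By Markov's inequality, the error exceeds $\eps n$ with probability at most $\eps$.

\paragraph{Running time analysis.}
In expectation, the algorithm generates and reads $\tilde O(n)\poly(L)$ bits of each padded trace, and there are
$O(n)$ blocks. Once prefix sums are computed, one alignment takes $O(\sum_{i\le I}K_i)=O(N^6\log^2(n+L))$
operations. The remaining work is $\poly(T/\eps)$ per block, by Lemmas~\ref{lem:estimator} and~\ref{lem:decoder}. Since
$L\le T$, the total is $\tilde O(n)\poly(T/\eps)$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{A Matching Lower Bound}\label{sec:lower}

This section concerns the deletion channel, and does not use the parameters of Section~\ref{sec:prelims}. We
write $\mathrm I$ for mutual information.

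\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $B=\lfloor2^{h/2}\rfloor\le n$ and $k=\lfloor h/2-3\log h\rfloor$. Partition $x$ into at most $n/B$ blocks $x^1,x^2,\dots$ with
lengths between $B$ and $2B$. Let $Y^i$ list the $T$ strings that block $i$ contributes to the traces. The traces are a
function of $(Y^i)_i$, and each $Y^i$ is obtained from $x^i$ by an independent channel. So the mutual information
between $x$ and the traces is at most $\sum_i\mathrm I(x^i;Y^i)$.

Let $\mathcal E_i$ be the event that some string in $Y^i$ has more than $k$ bits. It is determined by $Y^i$ and is
independent of $x$. Moreover,
\[
  \Pr[\mathcal E_i]\le T(2B\rho)^{k+1}\le2^{h^2/4-2h\log h}\cdot2^{-(h/2-1)(h/2-3\log h)}=O(1/h).
\]
Block $i$ contributes the string $\alpha$ to a trace with probability
$\rho^{|\alpha|}(1-\rho)^{|x^i|-|\alpha|}\binom{x^i}\alpha$. Conditioned on the complement of $\mathcal E_i$, the law of $Y^i$ therefore
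depends on $x^i$ only through the counts $\binom{x^i}\alpha$ with $|\alpha|\le k$. These counts can be written down with
$O(2^kk\log B)=O(B/h)$ bits. Conditioned on $\mathcal E_i$, the information is at most $2B$. Thus
\[
  \mathrm I(x^i;Y^i)\le2B\Pr[\mathcal E_i]+O(B/h)=O(B/h).
\]
Summing over the blocks proves the first assertion.

If $\ED(x,z)\le n/10$, then $|z|\le1.1n$. Given $z$, the string $x$ is specified by at most $n/10$ unmatched positions
among the at most $2.1n$ positions of the two strings, together with its own unmatched bits. The number of such $x$
is at most $2^{2.1nH_2(1/21)+n/10}\le2^{0.7n}$, where $H_2$ is the binary entropy function. For uniform $x$, Fano's
inequality for lists bounds the success probability by $(O(n/h)+1)/(0.3n)=O(1/h)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The first part follows directly from Theorems~\ref{thm:main} and~\ref{thm:lower}. For the second, use
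Theorem~\ref{thm:main} with $\eps=1/(2n)$. Then $\Lambda=\log(1/\rho)+O(\log\log n)$ and
$\log T=O(\Lambda^2+\Lambda\sqrt{\log n})$, which proves both upper bounds.

For the lower bounds put $\rho'=\max(\rho,n^{-2})$. Traces with retention probability $\rho$ can be simulated from
traces with retention probability $\rho'$ by further deletions. So Theorem~\ref{thm:lower} applies with
$h=\min(\log(1/\rho),2\log n)$ whenever this quantity is large, and $2^{\Omega(h^2)}$ traces are necessary. This is
$n^{O(1)}$ only if $\log(1/\rho)=O(\sqrt{\log n})$, and $n^{o(1)}$ only if $\log(1/\rho)=o(\sqrt{\log n})$.
\end{proof}

\section{Conclusion}

Approximately reconstructing a random string takes $\exp(\Theta(\log^2(1/\rho)))$ deletion traces. Both bounds come
from one calculation: a block of $\poly(1/\rho)$ random bits is described by its counts of subsequences of length
$\Theta(\log(1/\rho))$, and each extra unit of length costs a factor $\poly(1/\rho)$ in the number of traces.

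Several questions remain. We have not determined the constant in the exponent, and our upper bound has a large
one. The lower bound is proved only for the deletion channel. Insertions carry information about the distances
between surviving bits, so the answer with insertions may be smaller. The optimal joint dependence on $\eps$ and
$\rho$ is also not determined here. Finally, our algorithm does not compute a median, so it does not decide whether
the median of many traces converges to the unknown string, as conjectured in~\cite{CDK21}.

\end{document}
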